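# Alternating knot groups have residually torsion-free nilpotent commutator subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the commutator subgroup of every alternating knot group is residually torsion-free nilpotent. The same holds for the Alexander subgroup of every pseudo-alternating link whose Alexander polynomial has relatively prime coefficients. This proves a conjecture of Johnson, who treated two-bridge links, and removes the prime-power hypothesis from a theorem of Mayland and Murasugi. It follows that every positive knot is minimal under ribbon concordance. We also determine exactly which two-bridge links have a residually torsion-free nilpotent Alexander subgroup.

## 1. Introduction

Let $L\subset S^3$ be an oriented link with group $\pi(L)$. Its *Alexander subgroup* $Y(L)$ is the kernel of the map $\pi(L)\to\mathbb Z$ sending every oriented meridian to $1$. For a knot this is the commutator subgroup. Call the one-variable Alexander polynomial $\Delta_L$ *primitive* if its coefficients have greatest common divisor $1$. This always holds for knots.

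We abbreviate "residually torsion-free nilpotent" to RTFN. A group is *parafree of rank $n$* if it is residually nilpotent and has the same quotients by the terms of the lower central series as a free group of rank $n$.

### Previous results

If $L$ is fibred, then $Y(L)$ is free and hence RTFN. Beyond this, the best results I know are the following.

* Mayland and Murasugi [MM], extending Mayland [Ma], proved that $Y(K)$ is RTFN for pseudo-alternating knots $K$ such that the leading coefficient of $\Delta_K$ is a **prime power**.
* Johnson [J1, Theorem 1.1] proved it for **two-bridge** links with primitive Alexander polynomial. In [J2] he applied Mayland's method to certain pretzel knots.

Following a question of Mayland, Johnson conjectured that "two-bridge" can be replaced by "alternating" [J1, Conjecture 1.4].

### New results

Let $\Gamma\subset S^2\subset S^3$ be a connected plane bipartite graph, possibly with multiple edges. Replace each vertex by a disc in $S^2$ and each edge by a half-twisted band, with all twists of the same handedness. The result $S_\Gamma$, with either orientation, is a *primitive flat surface*. These are the Seifert surfaces of special alternating diagrams.

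A link is *pseudo-alternating* if it bounds an iterated Murasugi sum of primitive flat surfaces. Non-split homogeneous links are pseudo-alternating, and they include all non-split alternating links and all non-split positive links [Cr].

Let $\mathcal S$ be the class of iterated Murasugi sums of primitive flat surfaces and fibre surfaces.

**Theorem A.** *Let $L$ bound a surface $S\in\mathcal S$ with first Betti number $n$, and suppose that $\Delta_L$ is primitive. Then:*

1. *$Y(L)$ is an ascending union of finitely presented parafree groups of rank $n$.*
2. *$Y(L)$ embeds in the free pro-$p$ group of rank $n$ for every prime $p$ not dividing the leading coefficient of $\Delta_L$.*
3. *$Y(L)$ is RTFN.*

Split links have $\Delta_L=0$. So Theorem A applies to every alternating link with primitive Alexander polynomial, which proves Johnson's conjecture. It applies to every alternating, positive or homogeneous knot. A simple case not covered by the results above is the pretzel knot $P(3,3,5)$, with $\Delta=10t^2-19t+10$.

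Primitivity cannot simply be dropped [J1, Remark 1.2]. For two-bridge links we find all the exceptions.

**Theorem B.** *Let $L$ be a non-split oriented two-bridge link. Then $Y(L)$ fails to be RTFN if and only if $L$ bounds an unknotted oriented annulus with $k$ full twists, where $|k|\ge2$.*

**Corollary C.** *Let $L$ be as in Theorem A, or a hyperbolic two-bridge link. If all roots of $\Delta_L$ are real and positive, then $\pi(L)$ is bi-orderable.*

**Corollary D.** *Every pseudo-alternating knot whose genus equals its smooth slice genus is minimal under ribbon concordance. In particular, every positive knot is minimal.*

Minimality of positive knots was conjectured by Boninger and Greene and asked by Tagami; see [Bo, Conjecture 1.1]. It was known for positive knots that are fibred, special alternating or two-bridge, or whose Alexander polynomial has prime-power leading coefficient [Bo].

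### Method

As in Mayland's work, we write $Y(L)$ as a union of groups $G$, each obtained by stacking finitely many copies of $S^3\setminus S$. We show that $[G,G]$ is free and that the multivariable Alexander module of $G$ is torsion-free. Residual nilpotence then follows, in the spirit of Baumslag's criterion for free-by-cyclic groups [Ba].

The main new step is torsion-freeness. Torsion would force the Newton polytopes attached to two different levels of the stack to have a common Minkowski summand. Primitivity bounds the Gram determinants of the Seifert form along such a summand from below. A count of spanning trees contradicts this bound.

## 2. Good surfaces

### Polytopes

For a convex polytope $P$, let $W(P)$ be the linear span of $P-P$. It is spanned by the edge directions of $P$. We call $P$ a *summand* of $Q$ if $Q=P+P'$ for some polytope $P'$. In that case:

* every edge of $P$ is parallel to an edge of $Q$;
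* every point of $Q$ lies in a translate of $P$ contained in $Q$.

The Newton polytope of a product of Laurent polynomials over a domain is the sum of their Newton polytopes.

**Lemma 2.1.** *Let $W_1,W_2$ be subspaces with $W_1\cap W_2=0$. Suppose each edge of $P$ is parallel to $W_1$ or to $W_2$. Then $P=P_1+P_2$, where $W(P_k)$ is spanned by the edges of $P$ parallel to $W_k$.*

*Proof.* Translate $P$ into $W_1\oplus W_2$ and let $P_1,P_2$ be its projections. Write a linear functional as $\ell=\ell_1+\ell_2$, with $\ell_k$ factoring through the $k$th projection. Let $v$ be a vertex maximizing $\ell$. Along any edge leaving $v$, the change in $\ell_k$ is either zero or the change in $\ell$, so it is nonpositive. Hence $v$ maximizes both $\ell_1$ and $\ell_2$. Thus $P$ and $P_1+P_2$ have the same support function. ∎

Given a basis $b_1,\dots,b_n$ of a lattice, call the vectors $\pm b_i$ and $b_i-b_j$ $(i\neq j)$ *roots*. Total unimodularity of incidence matrices of directed graphs gives the following fact.

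**(U)** Linearly independent roots form a basis of the group of lattice points in their span. Every root in that span has coordinates in $\{0,\pm1\}$ with respect to this basis.

### Seifert surfaces

All Seifert surfaces are connected and oriented. For such a surface $S$, put
$$F=\pi_1S,\qquad H=\pi_1(S^3\setminus S),\qquad \Lambda=H_1(S^3\setminus S)\cong\mathbb Z^n .$$
Write $i_\pm$ for the two push-off maps, on fundamental groups or on homology. Linking number is a perfect pairing $\Lambda\times H_1(S)\to\mathbb Z$, and
$$\operatorname{lk}(i_+w,w')=\operatorname{lk}(i_-w',w),\qquad \Delta_L(t)=\det(i_+-t\,i_-).$$

Suppose that $H$ is free and $\det i_+\ne0$. Then $|\det i_+|=|\det i_-|$ is the absolute value of the leading coefficient of $\Delta_L$. Define a bilinear form on $\Lambda\otimes\mathbb Q$ by
$$\beta(y,y')=\operatorname{lk}(y,i_+^{-1}y').$$
The identity for linking numbers gives
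$$\beta(y,i_+w)=\operatorname{lk}(y,w)=\beta(i_-w,y),\tag{1}$$
$$\beta(i_+w,i_+w')=\beta(i_-w,i_-w').\tag{2}$$
Reversing the orientation of $S$ exchanges $i_+$ and $i_-$. By (1), it transposes $\beta$.

Choose free bases of $F$ and $H$. Let $J$ be the Fox Jacobian of $i_+$, an $n\times n$ matrix over $\mathbb ZH$ with rows indexed by the basis of $F$. Let $f\in\mathbb Z[\Lambda]$ be the determinant of its abelianization, and let $Q$ be the Newton polytope of $f$. The sum of the coefficients of $f$ is $\pm\det i_+$.

The two-term complex with boundary map $J$ is chain homotopy equivalent to the relative $\mathbb ZH$-chain complex of the mapping cylinder of $i_+$. Any other square matrix with this property becomes invertible over the same $\mathbb ZH$-rings as $J$. It also gives the same $f$ up to a unit, since $f$ generates the zeroth Fitting ideal of the abelianized cokernel.

For a group $G$ and a homomorphism $\phi\colon G\to\mathbb Z$, the *Novikov ring* $\widehat{\mathbb ZG}_\phi$ consists of the formal sums $\sum n_gg$ that have, for each $c$, only finitely many nonzero terms with $\phi(g)\le c$.

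**Definition.** The surface $S$ is *good* if the following hold.

* **(G1)** $H$ is free and $\det i_+\ne0$.
* **(G2)** There is a finite set $\Omega\subset\Lambda\setminus\{0\}$ such that $J$ is invertible over $\widehat{\mathbb ZH}_\phi$ whenever $\phi$ vanishes on no element of $\Omega$.
* **(G3)** The nonzero coefficients of $f$ are $\pm1$. For some basis of $\Lambda$, every edge of $Q$ is parallel to a root.
* **(G4)** For every summand $P$ of $Q$ other than a point, there are $y_1,\dots,y_d\in\Lambda\cap W(P)$ with
$$0<\bigl|\det\bigl(\beta(y_i,y_j)\bigr)\bigr|<1 .$$

Fibre surfaces are good. For them $i_+\colon F\to H$ is an isomorphism, so $J$ is invertible over $\mathbb ZH$ and $Q$ is a point.

## 3. Primitive flat surfaces are good

Let $\Gamma$ have black vertices $U$, white vertices $V$, edges $E\neq\emptyset$ and faces $R$. Direct each edge $e$ from its black end $u(e)$ to its white end $v(e)$. Let $r(e)$ be the face on its left. Fix $u_0\in U$, $v_0\in V$ and $r_0\in R$.

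### 3.1. A weighted Laplacian

The complement of $S_\Gamma$ is homotopy equivalent to a graph $\Theta$. This graph has a vertex $\top$ above $S^2$, a vertex $\bot$ below it, and one edge from $\top$ to $\bot$ through each face. So $H$ is free on the loops $g_r=r\,r_0^{-1}$, $r\ne r_0$. Put $g_{r_0}=1$. We identify $\Lambda$ with the vectors of coordinate sum zero in $\mathbb Z^R$, so that $g_r$ has class $\mathbf e_r-\mathbf e_{r_0}$.

The positive normal points to one side of $S^2$ on the black discs and to the other side on the white discs. It turns over through the same side of every directed band, because all twists have the same handedness. So, after naming the sides of $S^2$ and orienting $S^2$ suitably, $i_+$ is the graph map
$$\Gamma\to\Theta,\qquad U\to\top,\quad V\to\bot,\quad e\mapsto r(e).$$

Relative to $\Gamma$, its mapping cylinder has $0$-cells $\top,\bot$, $1$-cells indexed by $U\sqcup V\sqcup R$, and $2$-cells indexed by $E$. With suitable lifts of the cells,
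$$\partial e=u(e)+r(e)-g_{r(e)}\,v(e).\tag{3}$$
Factor out the contractible subcomplex spanned by $u_0,v_0,\top,\bot$. This leaves a two-term complex, given by (3) with $u_0=v_0=0$.

Triangulate $S^2$ by joining a point in each face to all corners of that face. The segments joining $U$ to $R$ form a plane bipartite graph $\mathcal G$. Each segment separates the triangle on the left of an edge $e$ of $\Gamma$ from the triangle on the right of the next edge at $u(e)$. Label this segment $e$. It joins $u(e)$ to $r(e)$.

The faces of $\mathcal G$ are the open stars of the white vertices. These are discs, so $\mathcal G$ is connected. Its planar dual $\mathcal D$ has vertex set $V$ and edge set $E$. Direct the edge $e$ of $\mathcal D$ from $v(e)$ to its other end, which we call $v'(e)$.

For each $r\in R$, the edges with $r(e)=r$ form a closed directed walk $C_r$ in $\mathcal D$ through the white corners of $r$. As $\mathcal D$ is connected, it is therefore strongly connected.

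Let $Z\subset\mathbb Z^E$ consist of the functions whose sum at every vertex of $\mathcal G$ is zero. This is the cycle lattice of $\mathcal G$ when all edges are directed from $R$ to $U$. So it has as a basis the face boundaries
$$z_v(e)=[v(e)=v]-[v'(e)=v],\qquad v\in V\setminus\{v_0\}.$$
The map $\mathbb Z^E\to\mathbb Z^{(U\setminus u_0)\sqcup R}$ given by $e\mapsto u(e)+r(e)$ is onto, with kernel $Z$. Cancelling this part of (3), we may replace $J$ by the square matrix
$$\mathcal L=\sum_{r\in R}g_r\mathcal L_r ,$$
indexed by $V\setminus\{v_0\}$. Here the integer matrices $\mathcal L_r$ are defined by
$$\xi^{T}\mathcal L_r\,\eta=\sum_{e\in C_r}\bigl(\xi(v(e))-\xi(v'(e))\bigr)\,\eta(v(e))\tag{4}$$
for functions $\xi,\eta$ on $V$ vanishing at $v_0$. Thus $\mathcal L$ is the reduced Laplacian of $\mathcal D$, with weight $g_{r(e)}$ on the edge $e$.

### 3.2. Properties (G1) and (G3)

For $T\subset E$, define $a(T)\in\mathbb Z^R$ by $a(T)_r=|T\cap C_r|$. Let
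$$\mathcal P=\{a(T):T\text{ is a spanning tree of }\mathcal D\},$$
where directions are ignored. The spanning trees of $\mathcal G$ are the complements of those of $\mathcal D$. For a spanning tree of $\mathcal G$, the vector $a(T)$ is its *degree vector*, listing its degrees at the vertices in $R$. Hence $|\mathcal P|$ is also the number of degree vectors of spanning trees of $\mathcal G$.

An *arborescence* is a spanning tree of $\mathcal D$ directed towards $v_0$. The next lemma is due to Kálmán [Ka, Theorem 10.1]. We include a short proof, using weights as in Postnikov's work on root polytopes [Po].

**Lemma 3.1.** *Each element of $\mathcal P$ equals $a(T)$ for exactly one arborescence $T$.*

*Proof.* Fix the degree vector $d$ of a spanning tree of $\mathcal G$. We must show that exactly one arborescence has a complement with degree vector $d$. Call $y\in\mathbb R_{\ge0}^E$ a *flow* if its sum is $1$ at each $u\in U$ and $d_r-1+1/|R|$ at each $r\in R$.

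(i) Every spanning tree $T$ of $\mathcal G$ with degree vector $d$ is the support of a flow. For $e\in T$, let $R_e$ be the set of elements of $R$ in the component of $T-e$ containing $r(e)$, and put $y(e)=|R_e|/|R|$. At a vertex $u$, the sets $R_e$ partition $R$. At a vertex $r$, their complements partition $R\setminus\{r\}$. This gives the required sums.

(ii) If a spanning tree $T$ of $\mathcal G$ contains the support of a flow, then $T$ has degree vector $d$. Indeed $y\le1$, so $\deg_Tr\ge d_r$ for all $r$, and both sides have the same sum over $R$.

Fix one flow $y$, and regard $y(e)$ as the length of $e$ in $\mathcal D$. The functions with the same vertex sums as $y$ are
$$y_\psi(e)=y(e)-\psi(v(e))+\psi(v'(e)),\qquad \psi\in\mathbb R^V,\quad \psi(v_0)=0 .$$
Such a function is nonnegative and vanishes on some arborescence if and only if $\psi$ is the directed distance to $v_0$. So exactly one flow vanishes on an arborescence. Existence now follows from (ii). By (i), any arborescence of the required kind is the zero set of this flow, which gives uniqueness. ∎

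Tutte's matrix-tree theorem says that the abelianized determinant of $\mathcal L$ is the sum, over all arborescences, of the product of the edge weights. So, up to a unit,
$$f=\sum_{a\in\mathcal P}\ \prod_{r\in R}g_r^{a_r},\qquad\text{and hence}\qquad |\det i_+|=|\mathcal P|\geq 1.\tag{5}$$
This agrees with the computation of Juhász, Kálmán and Rasmussen [JKR]. It proves (G1).

All elements of $\mathcal P$ have the same coordinate sum. So the monomials in (5) are distinct, and $Q$ is the convex hull of $\mathcal P$ up to translation. Thus $Q$ is a linear image of the spanning tree polytope of $\mathcal D$. The edges of that polytope, as of any matroid base polytope, are parallel to differences of two coordinate vectors. Hence every edge of $Q$ is parallel to some $\mathbf e_r-\mathbf e_s$. This proves (G3).

### 3.3. Property (G2)

Let $\Omega=\{\mathbf e_r-\mathbf e_s:r\ne s\}$, and suppose $\phi$ vanishes nowhere on $\Omega$. Number the faces $1,\dots,k$ so that $\phi(g_1)<\dots<\phi(g_k)$.

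Let $N_j$ be the lattice of integer functions on $V$ that vanish at $v_0$ and are constant on each of $C_1,\dots,C_j$. Then $N_0\supset N_1\supset\dots\supset N_k=0$, and each term is a direct summand of the previous one. Write $N_{j-1}=M_j\oplus N_j$, and express $\mathcal L$ in a basis adapted to $N_0=\bigoplus M_j$.

Since $C_l$ is a closed walk, (4) shows that $\xi^T\mathcal L_l\eta=0$ if either $\xi$ or $\eta$ lies in $N_l$. So the $(i,j)$ block of $\mathcal L$ involves only the $g_l$ with $l\ge\max(i,j)$.

Multiply the $i$th block row on the left by $g_i^{-1}$. The result is $T_0+T_1$, where $T_0$ is a block triangular integer matrix and the entries of $T_1$ are supported where $\phi>0$. The $i$th diagonal block of $T_0$ is the restriction of $\mathcal L_i$ to $M_i$. It is nonsingular, because
$$\xi^T\mathcal L_i\,\xi=\tfrac12\sum_{e\in C_i}\bigl(\xi(v(e))-\xi(v'(e))\bigr)^2>0\qquad\text{for }0\ne\xi\in M_i .$$

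So $\det T_0\ne0$. It is also the constant term of the abelianized determinant of $T_0+T_1$, so up to sign it is a coefficient of $f$. Hence $\det T_0=\pm1$. Now $T_0(1+T_0^{-1}T_1)$ is invertible over $\widehat{\mathbb ZH}_\phi$ by the geometric series. This proves (G2).

### 3.4. Property (G4)

Let $P$ be a summand of $Q$ other than a point. Form a graph on $R$ by joining $r$ to $s$ when $P$ has an edge parallel to $\mathbf e_r-\mathbf e_s$. Let $B$ be a component with $|B|\ge2$. By Lemma 2.1, we may replace $P$ by one of its summands and assume that $W(P)$ is the space of sum-zero vectors supported on $B$.

For $B'\subset R$, write $E_{B'}=\bigcup_{r\in B'}C_r$ and $\sigma_{B'}(a)=\sum_{r\in B'}a_r$.

**Step 1: the edges $E_B$ form a connected subgraph both in $\mathcal D$ and in $\mathcal G$.**

The functional $\sigma_B$ is constant on $P$. So the faces of $Q$ where it is maximal and minimal each contain a translate of $P$. Hence, if $\emptyset\ne B'\subsetneq B$, then $\sigma_{B'}$ is nonconstant on both faces.

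Suppose $E_B$ is disconnected in $\mathcal D$. Each $C_r$ is connected, so there is a proper partition $B=B'\sqcup B''$ with $E_{B'}$ and $E_{B''}$ vertex-disjoint. A spanning tree with as many edges as possible in $E_B$ meets $E_B$ in a maximal forest. It therefore meets $E_{B'}$ in a maximal forest. So $\sigma_{B'}$ is constant on the face maximizing $\sigma_B$, a contradiction.

In $\mathcal G$, each $C_r$ is the star of $r$, so it is again connected. The same argument applies to spanning trees of $\mathcal G$ and the face minimizing $\sigma_B$.

**Step 2: a ratio of determinants.**

We may take $r_0\in B$. The vectors $y_r=\mathbf e_r-\mathbf e_{r_0}$, $r\ne r_0$, form a basis of $\Lambda$. Up to a global sign, the dual basis of $H_1(S_\Gamma)$ consists of the face boundaries $\partial r$. Let $\mathsf A$ be the matrix of $i_+$ in these bases. It is a Seifert matrix, and the matrix of $\beta$ is $\mathsf A^{-1}$. Jacobi's identity for complementary minors gives
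$$\det\bigl(\beta(y_r,y_s)\bigr)_{r,s\in B\setminus r_0}=\frac{\det\mathsf A'}{\det\mathsf A},\tag{6}$$
where $\mathsf A'$ is the principal submatrix indexed by $R\setminus B$. An empty determinant is $1$.

Suppose two distinct faces of $\Gamma$ meet a white vertex. Split that vertex along an arc joining a corner of one face to a corner of the other. The two faces merge into a disc that meets both new vertices, and the other faces are unchanged. So the graph remains connected, plane and bipartite.

Since $E_B$ is connected in $\mathcal D$, we can merge all the faces in $B$ by $|B|-1$ such splittings. Call the resulting graph $\Gamma'$. The surface $S_{\Gamma'}$ is $S_\Gamma$ cut along arcs, and its homology has basis $\partial r$, $r\in R\setminus B$. So $\mathsf A'$ is a Seifert matrix for it.

Let $\mathcal G'$ and $\mathcal P'$ be the objects associated with $\Gamma'$. By (5), the absolute value of (6) is $|\mathcal P'|/|\mathcal P|$, which is positive.

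**Step 3: $|\mathcal P'|<|\mathcal P|$.**

As an abstract graph, $\mathcal G'$ is $\mathcal G$ with the vertices in $B$ identified. A spanning tree of $\mathcal G'$ is thus a spanning forest of $\mathcal G$ with exactly one vertex of $B$ in each component. Since $E_B$ is connected in $\mathcal G$, this forest extends to a spanning tree of $\mathcal G$ by adding edges of $E_B$.

The extension leaves the degrees at $R\setminus B$ unchanged, and those degrees determine the degree vector in $\mathcal G'$. Therefore
$$|\mathcal P'|\le|\operatorname{pr}(\mathcal P)|,$$
where $\operatorname{pr}\colon\mathbb R^R\to\mathbb R^{R\setminus B}$ is the projection.

The preimage in $Q$ of a vertex of $\operatorname{pr}(Q)$ is a face of $Q$. Since $\operatorname{pr}$ is constant on $P$, this face contains a translate of $P$. It therefore has at least two vertices, and these lie in $\mathcal P$. So $\operatorname{pr}$ is not injective on $\mathcal P$, and $|\mathcal P'|<|\mathcal P|$.

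This proves (G4), so $S_\Gamma$ is good.

## 4. Murasugi sums

Let $S$ be a Murasugi sum of $S_1$ and $S_2$. Thus a sphere $\Sigma$ divides $S^3$ into balls $O_1,O_2$, with $S_k=S\cap O_k$. The intersection $D=S\cap\Sigma$ is a polygon, and $S_1\setminus D$ and $S_2\setminus D$ are attached to it along alternate sides. Number the balls so that the positive normal of $D$ points into $O_1$.

In this section, subscripts $1,2$ refer to the objects associated with $S_1,S_2$, and $i_1,i_2$ are their positive push-offs. The following description goes back to Stallings [St2].

**Lemma 4.1.** *We have $F=F_1*F_2$ and $H=H_1*H_2$, with $i_+|F_1=i_1$. Moreover, $F_2$ has a free basis $\{w_j\}$ such that*
$$i_+(w_j)=c_j\,i_2(w_j)\,c_j'\qquad\text{with }c_j,c'_j\in H_1 .$$

*Proof.* The sets $O_k\setminus S_k$ meet in the open disc $\Sigma\setminus D$, and the sets $O_k\setminus D$ are contractible. Van Kampen's theorem gives $\pi_1(O_k\setminus S_k)=H_k$ and both free product decompositions. It also shows that the inclusion $S^3\setminus S\subset S^3\setminus S_k$ induces the projection $H\to H_k$. The positive push-off of $S_1$ lies in $O_1$, so $i_+|F_1=i_1$.

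Choose a basis of $F_2$ represented by loops that start at the centre of $D$, leave $D$ once, and return. The positive push-off of such a loop starts in $O_1$, crosses once into $O_2$, and crosses back. So its class is $c\,h\,c'$ with $c,c'\in H_1$ and $h\in H_2$. Projecting to $H_2$ shows that $h=i_2(w_j)$. ∎

**Proposition 4.2.** *Every surface in $\mathcal S$ is good, with either orientation.*

*Proof.* The class $\mathcal S$ is closed under reversing orientation. So it suffices to show that $S$ is good when $S_1$ and $S_2$ are. By Lemma 4.1,
$$J=\begin{pmatrix}J_1&0\\ *&\operatorname{diag}(c_j)\,J_2\end{pmatrix}.$$
This gives (G1), and it gives (G2) with $\Omega=\Omega_1\cup\Omega_2$. Also $\Lambda=\Lambda_1\oplus\Lambda_2$, and up to a unit $f=f_1f_2$, a product of polynomials in disjoint sets of variables. Hence $Q=Q_1\times Q_2$ up to translation, and (G3) holds.

We claim that $\beta$ restricts to $\beta_k$ on $\Lambda_k$. For $y'\in\Lambda_1$ we have $i_+^{-1}y'=i_1^{-1}y'$. For $y'\in\Lambda_2$ we have $i_+^{-1}y'=i_2^{-1}y'+w$ with $w\in H_1(S_1;\mathbb Q)$. The class $w$ has zero linking with $\Lambda_2$, since $\Lambda_2$ is carried by the interior of $O_2$. This proves the claim.

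Let $P$ be a summand of $Q$ other than a point. By Lemma 2.1, it is the product of its two projections $P_1,P_2$. Projecting the equation $Q=P+P'$ shows that $P_k$ is a summand of $Q_k$. Some $P_k$ is not a point, and $W(P_k)\subset W(P)$. So (G4) for $S_k$ gives (G4) for $S$. ∎

## 5. Proof of Theorem A

Let $S\in\mathcal S$. We may assume $n\ge1$. Write $J_+,f_+,Q_+$ for the objects of Section 2, and $J_-,f_-,Q_-$ for those of the reversed surface.

The maps $i_\pm\colon F\to H$ are injective. Indeed, their images are free of rank $n$ by (G1), and free groups of finite rank are Hopfian. Cutting the infinite cyclic cover along the lifts of $S$ gives
$$Y(L)=\cdots *_F H_{-1}*_F H_0*_F H_1*_F\cdots.\tag{7}$$
Here each $H_j$ is a copy of $H$, and $i_+(w)\in H_j$ is identified with $i_-(w)\in H_{j+1}$.

Assume from now on that $\Delta_L$ is primitive. Fix $m\ge1$ and put
$$G=H_0*_F\cdots*_FH_m .$$
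Let $X$ be the $2$-complex of the evident presentation, with $(m+1)n$ generators and $mn$ relators. Its Fox matrix is
$$\mathcal J=\begin{pmatrix}J_+&-J_-&&\\&\ddots&\ddots&\\&&J_+&-J_-\end{pmatrix},$$
where the entries in block column $j$ lie in $\mathbb ZH_j$, for $0\le j\le m$.

### 5.1. Homology

The cellular boundary map $C_2(X)\to C_1(X)$ is
$$H_1(S)^m\to\Lambda^{m+1},\qquad (w_0,\dots,w_{m-1})\mapsto(i_+w_j-i_-w_{j-1})_{j=0}^m,\tag{8}$$
where $w_{-1}=w_m=0$. In polynomial notation it sends $\sum w_jt^j$ to $(i_+-ti_-)\sum w_jt^j$. Since $\Delta_L$ is primitive, it is injective modulo every prime. Hence
$$H_2(X)=0,\qquad A:=H_1(G)\cong\mathbb Z^n.$$

Stallings' theorem [St1] says that a homomorphism that is bijective on first homology and surjective on second homology induces isomorphisms modulo each term of the lower central series. So $G$ has the same such quotients as a free group of rank $n$. In particular, its pro-$p$ completion is free pro-$p$ of rank $n$ for every prime $p$.

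Let $\iota_j\colon\Lambda\to A$ be induced by $H_j\subset G$, and put $\Lambda_j=\iota_j\Lambda$. Since $\iota_ji_+=\iota_{j+1}i_-$, all the $\iota_j$ have the same rational image. So each is a rational isomorphism. By (2), they all carry $\beta$ to the same form on $A\otimes\mathbb Q$, which we also call $\beta$.

**Lemma 5.1.** *If $j<l$ and $x\in\Lambda_j\cap\Lambda_l$, then $\beta(\Lambda_j,x)\subset\mathbb Z$ and $\beta(x,\Lambda_l)\subset\mathbb Z$.*

*Proof.* Write $x=\iota_jy=\iota_ly'$. The vector with $y$ in position $j$, $-y'$ in position $l$, and zeros elsewhere is in the image of (8). Since $i_\pm$ are injective, its preimage has $w_k=0$ for $k<j$ and for $k\ge l$. So $y=i_+w_j$ and $y'=i_-w_{l-1}$. Now apply (1). ∎

### 5.2. Different levels have no common summand

**Proposition 5.2.** *If $j<l$, every common summand of $\iota_jQ_+$ and $\iota_lQ_-$ is a point.*

*Proof.* Suppose not. Let $P$ be a common summand of least positive dimension, and put $W=W(P)$.

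By (G3), each edge of $P$ is parallel both to a root $\rho$ of $\Lambda_j$ and to a root $\lambda\rho$ of $\Lambda_l$, where $\lambda>0$ is rational. We first show that $\lambda$ does not depend on the edge.

Choose edges whose roots $\rho_1,\dots,\rho_d$ form a basis of $W$, with ratios $\lambda_1,\dots,\lambda_d$. For any other edge, write $\rho=\sum c_k\rho_k$. Then
$$\lambda\rho=\sum_k \frac{c_k\lambda}{\lambda_k}\,(\lambda_k\rho_k).$$
By (U) in the two lattices, both $c_k$ and $c_k\lambda/\lambda_k$ lie in $\{0,\pm1\}$. So $\lambda_k=\lambda$ whenever $c_k\ne0$.

Thus each edge is parallel either to the span of the $\rho_k$ with $\lambda_k=\lambda_1$, or to the span of the remaining $\rho_k$. By Lemma 2.1 and the minimality of $P$, all the $\lambda_k$ are equal.

Write their common value as $a/b$, with $a,b$ coprime positive integers. Put $M_j=\Lambda_j\cap W$ and $M_l=\Lambda_l\cap W$. By (U), we have $M_l=(a/b)M_j$, so
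$$M:=aM_j=bM_l\subset\Lambda_j\cap\Lambda_l .$$
Lemma 5.1 gives
$$\beta(M,M)=a\,\beta(M_j,M)\subset a\mathbb Z,\qquad \beta(M,M)=b\,\beta(M,M_l)\subset b\mathbb Z .$$
Hence $\beta(M,M)\subset ab\,\mathbb Z$, and therefore
$$\beta(M_j,M_j)\subset\tfrac ba\,\mathbb Z,\qquad\beta(M_l,M_l)\subset\tfrac ab\,\mathbb Z .$$

One of $b/a$ and $a/b$ is at least $1$. In the corresponding lattice, every nonzero Gram determinant has absolute value at least $1$. This contradicts (G4), either for $S$ or for the reversed surface. ∎

**Corollary 5.3.** *For every prime $p$, the $\mathbb F_p[A]$-module $\mathcal M$ presented by the rows of $\mathcal J$ is torsion-free.*

*Proof.* The ring $\mathbb F_p[A]$ is a unique factorization domain. If $\mathcal M$ has torsion, there are a prime element $q$ and row vectors $x,c$ with $qx=c\mathcal J$, where $x$ is not in the row space of $\mathcal J$. Then $c\not\equiv0$ and $c\mathcal J\equiv0$ modulo $q$.

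Let $c_j$ and $c_{l-1}$ be the first and last blocks of $c$ that are nonzero modulo $q$. Then $j<l$. Block columns $j$ and $l$ give $c_jJ_+\equiv0$ and $c_{l-1}J_-\equiv0$. Since $\mathbb F_p[A]/(q)$ is a domain, $q$ divides the reductions of both $\iota_jf_+$ and $\iota_lf_-$.

By (G3), reduction modulo $p$ does not change their Newton polytopes. So the Newton polytope of $q$ is a common summand of $\iota_jQ_+$ and $\iota_lQ_-$. By Proposition 5.2 it is a point. Then $q$ is a unit, a contradiction. ∎

### 5.3. The commutator subgroup of $G$

**Lemma 5.4.** *The group $K=[G,G]$ is free.*

*Proof.* This is an instance of Fisher's criterion [Fi, Theorem D]; we give the argument. Choose $\phi\colon G\to\mathbb Z$ that vanishes on no element of any $\iota_j\Omega$. By (G2), the first $m$ block columns of $\mathcal J$ form a matrix that is invertible over both $\widehat{\mathbb ZG}_\phi$ and $\widehat{\mathbb ZG}_{-\phi}$.

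Let $N$ be any module over $\ker\phi$, and let $C$ be the coinduced $G$-module. It consists of the $\ker\phi$-equivariant functions $\xi\colon G\to N$, with action $(g\xi)(x)=\xi(xg)$. Let $C_\pm$ be the submodule of functions that vanish wherever $\pm\phi$ is sufficiently large. Then $C=C_++C_-$, and the action on $C_\pm$ extends to $\widehat{\mathbb ZG}_{\pm\phi}$.

It follows that $\mathcal J\colon C^{(m+1)n}\to C^{mn}$ is onto, that is, $H^2(X;C)=0$. By Shapiro's lemma, $H^2(\ker\phi;N)=H^2(G;C)$, and this group embeds in $H^2(X;C)$. So $\ker\phi$ has cohomological dimension at most $1$. By the Stallings–Swan theorem [Sw] it is free, and so is its subgroup $K$. ∎

### 5.4. Residual properties

We use standard facts about pro-$p$ groups [RZ]:

* closed subgroups of free pro-$p$ groups are free pro-$p$;
* finitely generated pro-$p$ groups are Hopfian;
* a free group embeds in its pro-$p$ completion.

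A free pro-$p$ group of finite rank is also RTFN as an abstract group, by the Magnus embedding in noncommutative power series over $\mathbb Z_p$.

**Proposition 5.5.** *The group $G$ is residually a finite $p$-group for every prime $p$. Hence it is parafree of rank $n$.*

*Proof.* Put $\bar G=G/[K,K]K^p$. Let $\tilde X\to X$ be the cover with deck group $A$. Then
$$\mathcal M=C_1(\tilde X;\mathbb F_p)/\partial C_2(\tilde X;\mathbb F_p).$$
Sending a loop to its lift and its homology class defines the Magnus homomorphism $G\to\mathcal M\rtimes A$. Its kernel consists of the elements of $K$ that vanish in $H_1(\tilde X;\mathbb F_p)$. So $\bar G$ embeds in $\mathcal M\rtimes A$.

By Corollary 5.3, the finitely generated module $\mathcal M$ embeds in a free module $\mathbb F_p[A]^k$. The group $\mathbb F_p[A]^k\rtimes A$ is residually $p$, via its quotients $\mathbb F_p[A/p^sA]^k\rtimes A/p^sA$. So $\bar G$ is residually $p$.

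Let $\hat G$ be the pro-$p$ completion of $G$, which is free pro-$p$. Take distinct elements $x_1,\dots,x_d$ of a free basis of $K$. Let $\mathbf K$ be the closed subgroup of $\hat G$ generated by their images. It is free pro-$p$ of rank at most $d$.

In $\bar G$, the $x_i$ generate a copy of $(\mathbb Z/p)^d$. This finite subgroup injects into some finite $p$-quotient of $\bar G$. So $\mathbf K$ maps onto $(\mathbb Z/p)^d$ and has rank exactly $d$. By the Hopf property, the images of the $x_i$ form a free pro-$p$ basis of $\mathbf K$. Hence $\langle x_1,\dots,x_d\rangle$ injects into $\hat G$.

Every element of $K$ lies in such a subgroup, so $K$ injects into $\hat G$. Since $G/K\cong\mathbb Z^n$ is residually $p$, all of $G$ injects. ∎

By (7), $Y(L)$ is the ascending union of the groups $Y_m=H_{-m}*_F\cdots*_FH_m$. These are parafree of rank $n$ by Proposition 5.5. This proves part 1 of Theorem A.

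Suppose $p\nmid\det i_\pm$. Then $H_0\to Y_m$ is onto on first homology modulo $p$ for every $m$. So each inclusion $Y_m\to Y_{m+1}$ induces a surjection of pro-$p$ completions. Both completions are free of rank $n$, so this surjection is an isomorphism. The embeddings of the $Y_m$ in their completions therefore combine to embed $Y(L)$ in one free pro-$p$ group of rank $n$. This proves part 2, and part 3 follows. ∎

## 6. Two-bridge links

We use the following case of a theorem of Jaikin-Zapirain [JZ, Theorem 1.2].

> Let $K_0$ be a free group of finite rank inside its pro-$p$ completion $\mathbf F$. Let $K_{j+1}=\langle K_j,z_j\rangle\subset\mathbf F$, where $K_j\cap\langle z_j\rangle$ is a maximal abelian subgroup of $K_j$ for each $j$. Then each $K_{j+1}$ is the free product of $K_j$ and $\langle z_j\rangle$ amalgamated over their intersection.

**Proposition 6.1.** *Let $L$ be a hyperbolic link bounding an iterated Murasugi sum of fibre surfaces and unknotted annuli with nonzero numbers of full twists. Then $Y(L)$ is RTFN, whether or not $\Delta_L$ is primitive.*

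*Proof.* Call a homomorphism a *root extension* if it is a finite composition of isomorphisms and inclusions of the form $K\to\langle K,x\mid x^k=h\rangle$, with $h\in K$ and $k\ge2$. A pushout of a root extension is a root extension.

For a fibre surface or a twisted annulus, $i_\pm$ are root extensions. For a Murasugi sum, Lemma 4.1 factors $i_+$ as
$$F_1*F_2\xrightarrow{\,i_1*1\,}H_1*F_2\xrightarrow{\ \cong\ }H_1*F_2\xrightarrow{\,1*i_2\,}H_1*H_2 ,$$
where the middle map fixes $H_1$ and sends $w_j$ to $c_jw_jc_j'$. By induction and symmetry, $i_\pm$ are root extensions for the given surface.

This surface lies in $\mathcal S$, since a twisted annulus is $S_\Gamma$ for an even cycle $\Gamma$. So by (7), $Y(L)$ is the union of a chain $K_0\subset K_1\subset\cdots$ in which $K_0=H$ is free and
$$K_{j+1}=\langle K_j,x_j\mid x_j^{k_j}=h_j\rangle .$$
The integers $k_j\ge2$ take finitely many values. Choose a prime $p$ dividing none of them. (For two-bridge links, a chain of root extensions was first constructed in [J1].)

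Since $\pi(L)$ is torsion-free, $h_j\ne1$. Since $L$ is hyperbolic, the centralizer of $h_j$ in $\pi(L)$ is abelian. So any element of $K_j$ commuting with $h_j$ also commutes with $x_j$. By the normal form theorem for amalgams, such an element lies in $\langle h_j\rangle$. Thus $\langle h_j\rangle$ is maximal abelian in $K_j$.

We now embed the $K_j$ successively in the pro-$p$ completion $\mathbf F$ of $K_0$. Once $K_j$ is embedded, $h_j$ has a $k_j$th root $z_j\in\mathbf F$, because $p\nmid k_j$. By maximality, $K_j\cap\langle z_j\rangle=\langle h_j\rangle$. The quoted theorem shows that $x_j\mapsto z_j$ extends the embedding to $K_{j+1}$. So $Y(L)$ embeds in $\mathbf F$ and is RTFN. ∎

*Proof of Theorem B.* A non-split oriented two-bridge link bounds a linear plumbing of unknotted annuli with nonzero numbers of full twists [BZ, Chapter 12]. It is either hyperbolic or a $(2,q)$ torus link [Me, Corollary 2]. Proposition 6.1 covers the hyperbolic case.

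An oriented $(2,q)$ torus link is either fibred or bounds an unknotted annulus with $k$ full twists, $|k|\ge2$. In the first case $Y(L)$ is free. In the second case, (7) gives
$$Y(L)=\langle x_j\ (j\in\mathbb Z)\mid x_j^k=x_{j+1}^k\rangle .$$
Here $x_0\ne x_1$ but $x_0^k=x_1^k$. Roots are unique in RTFN groups, so $Y(L)$ is not RTFN. ∎

## 7. Proofs of the corollaries

*Proof of Corollary C.* By Linnell, Rhemtulla and Rolfsen [LRR], in the form of [CGW, Theorem B], a group $Y\rtimes\langle t\rangle$ is bi-orderable if the following hold: $Y$ is RTFN, $H_1(Y;\mathbb Q)$ is finite-dimensional, and all eigenvalues of $t$ on it are real and positive.

Here $Y(L)$ is RTFN by Theorem A or B. By (7), $H_1(Y(L);\mathbb Q)$ has dimension $n$, and the eigenvalues of $t$ are the roots of $\Delta_L$. ∎

*Proof of Corollary D.* Let $K_1$ be pseudo-alternating with genus equal to its slice genus, and let $K_0\le K_1$ in the ribbon concordance order. Boninger proved that these hypotheses imply $\Delta_{K_0}=\Delta_{K_1}$ [Bo, Proposition 4.4].

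Gordon proved that $K_0\le K_1$ implies $K_0=K_1$ whenever $Y(K_1)$ is residually nilpotent and the two Alexander polynomials have the same degree [Go, Lemma 3.4]. Theorem A supplies the residual nilpotence, so $K_0=K_1$.

Finally, positive knots are pseudo-alternating [Cr], and their genus equals their slice genus by work of Rudolph [Ru]; see [Bo, Section 2]. ∎

We leave open which alternating links with non-primitive Alexander polynomial have an RTFN Alexander subgroup, outside the cases treated in Section 6.
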